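\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.55cm]{geometry}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bA}{\mathbf A}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bS}{\mathbf S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\rk}{\mathrm{rk}}
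\newcommand{\eps}{\varepsilon}

\title[Estimating the distance to Reed--Muller codes]{The query complexity of estimating the distance to Reed--Muller codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to the exponent of a logarithm, how many queries are needed to estimate within $\eps$ the distance from a function $f:\F_p^n\to\F_p$ to the polynomials of degree at most $d$. For every fixed prime $p$ and every fixed $d$, we show that $\eps^{-2}\log^{O(1)}(1/\eps)$ queries suffice and that $\Omega(\eps^{-2}\log^d(1/\eps))$ are necessary. Hatami and Lovett had shown that the number of queries can be made independent of $n$, but gave no explicit bound. Our upper bound extends to all degree-structural properties. It rests on a sampling theorem: a random subspace of dimension polylogarithmic in $1/\eps$ preserves the distance up to $\eps$.
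\end{abstract}
\maketitle

\section{Introduction}

How many values of a function must be read in order to tell how well it can be approximated by a polynomial of low degree? We answer this question, up to a polylogarithmic factor, for every fixed degree and every fixed prime field.

Let $p$ be a prime and $\F:=\F_p$. The \emph{distance} $\dist(f,g)$ between $f,g:\F^n\to\F$ is the proportion of points at which they differ. For a property $\bP$ of such functions, $\dist(f,\bP)$ is the least distance from $f$ to a function satisfying $\bP$. The \emph{Reed--Muller code} $\RM_d$ is the property of being a polynomial of degree at most $d$.

\begin{definition}[Estimator]
An \emph{$(n,\eps)$-estimator} for $\bP$ is a randomized algorithm which queries values of a function $f:\F^n\to\F$ and, with probability at least $2/3$, returns a number within $\eps$ of $\dist(f,\bP)$. We write $q_{\bP}(\eps)$ for the least $q$ such that for every $n$ some $(n,\eps)$-estimator for $\bP$ makes at most $q$ queries.
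\end{definition}

The easier task of distinguishing distance $0$ from distance at least $\eps$ is well understood for $\RM_d$. It takes $O(1/\eps)$ queries~\cite{AKKLR,BKSSZ,BLR,KR}. Estimation is harder because it includes distances far beyond the list-decoding radius, where the number of nearly optimal polynomials can grow with $n$.

For $d=1$ the problem concerns large Fourier coefficients and can be handled with the ideas of Goldreich and Levin~\cite{GL}. For $p=d=2$, Samorodnitsky~\cite{Sam} used the Gowers $U^3$-norm to decide whether the distance is noticeably below $1/2$. Inverse theorems for the Gowers norms now have quasipolynomial bounds in high characteristic, by work of Mili\'cevi\'c~\cite{Mil26}. However, they determine the correlation with polynomials only up to a (quasi)polynomial distortion, and not up to a small additive error. In low characteristic the Gowers norms do not even detect this correlation, already for cubics over $\F_2$~\cite{GT,LMS}. There are also algorithms which find a correlating polynomial. Bri\"et and Castro-Silva~\cite{BC} find a nearly optimal quadratic over $\F_2$, and Kim, Li and Tidor~\cite{KLT} treat cubics with a weaker guarantee. Their query complexity necessarily grows with $n$.

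The general result on our question is due to Hatami and Lovett~\cite{HL}. They proved that the distance to any testable affine-invariant property can be estimated with a number of queries independent of $n$. In particular $q_{\RM_d}(\eps)$ is finite, which was new even for cubics over $\F_2$. Their proof combines the inverse theorem with a strong regularity lemma for polynomials, and it gives no explicit bound. We are not aware of any previous bound on $q_{\RM_d}(\eps)$ which is polynomial in $1/\eps$ for some $d\ge2$. Our main result determines this function up to the exponent of the logarithm.

\begin{theorem}\label{thm:main}
For every prime $p$ and every $d\ge1$ there are $c,C>0$ such that for all $0<\eps\le c$,
$$c\,\eps^{-2}\log^d(1/\eps)\ \le\ q_{\RM_d}(\eps)\ \le\ \eps^{-2}\log^C(1/\eps).$$
The upper bound is attained by a non-adaptive estimator, and the lower bound holds for adaptive ones.
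\end{theorem}

The upper bound follows from the next statement. Its qualitative form is proved in~\cite{HL}.

\begin{theorem}\label{thm:RMsample}
For every prime $p$ and every $d\ge1$ there is $C$ such that the following holds. Suppose $0<\eps\le1/2$ and $n\ge m\ge\log^C(2/\eps)$. Let $f:\F^n\to\F$, and let $W$ be a uniformly random $m$-dimensional affine subspace of $\F^n$. Then
$$\E\,\big|\dist(f|_W,\RM_d)-\dist(f,\RM_d)\big|\le\eps.$$
\end{theorem}

We prove this for an arbitrary pointwise optimization problem over tuples of polynomials (Theorem~\ref{thm:sample}). In Section~\ref{sec:app} we deduce that the upper bound of Theorem~\ref{thm:main} holds for every degree-structural property in the sense of~\cite{BFHHL}, and for correlation with non-classical polynomials. The exponent $C$ that we obtain is much larger than $d$, and we do not determine its best value.

Our approach comes from the theory of dense graphs and hypergraphs. Fischer and Newman~\cite{FN} showed that testable graph properties are estimable, and Carenini and Seth~\cite{CS} recently achieved this with polynomial loss. Joos, Kim, K\"uhn and Osthus~\cite{JKKO}, building on~\cite{AFNS,FN}, proved the qualitative statement for hypergraphs. Their key idea is that a regular description passes from an object to a random sample and back again, with only a small additive loss. A good solution on the sample can then be rebuilt on the whole object. We carry out such a transfer for polynomials, but between a space and a \emph{hyperplane}. Since the losses are additive, we can then descend one dimension at a time. This removes the need for an inverse theorem.

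Section~\ref{sec:sketch} outlines the argument and Section~\ref{sec:tools} collects definitions and known results. Section~\ref{sec:bias} contains the algebra needed in low characteristic. In Section~\ref{sec:hyper} we prove the transfer result for hyperplanes. The upper and lower bounds follow in Sections~\ref{sec:upper} and~\ref{sec:lower}, and the applications in Section~\ref{sec:app}.

\section{Proof sketch}\label{sec:sketch}

A polynomial that is close to $f$ on $V=\F^n$ remains close to $f$ on most subspaces. The difficulty is to show that a typical subspace does not admit a much better polynomial of its own.

\subsection{Transferring a decomposition to a hyperplane}
A weak regularity lemma writes a bounded function as a short combination of polynomial phases, plus a remainder whose correlation with every phase of degree $d$ is at most $\eta$. To show that the remainder stays uncorrelated on a small subspace is essentially our original problem. On a hyperplane this is immediate. The indicator function of a hyperplane is an average of linear phases, so on \emph{every} hyperplane all correlations of the remainder are at most $p\eta$.

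Hence there is one short list of polynomials on $V$ such that, on any hyperplane, any polynomial $Q$ correlating with $f$ differs from a member $P$ of the list by a biased polynomial. If $d<p$, known results then give $Q=P+\sum_iA_iB_i$, with few factors $A_i,B_i$, all of degree less than $d$.

\subsection{Transferring a solution back}
Once $P$ is fixed, choosing the best $A_i,B_i$ is an optimization problem of lower degree. Any solution to it on $V$ gives a polynomial of degree at most $d$ on $V$. So a hyperplane on which the original optimum is too large is also one on which the optimum of one of a few lower-degree problems is too large. By induction, the optimum increases by more than $p^{-t}$ on at most $p^{t^{O(1)}}$ hyperplanes, whatever the dimension of $V$.

An $i$-dimensional space has at least $p^i$ hyperplanes. Thus the step from dimension $i$ to dimension $i-1$ costs $\exp(-i^{\Omega(1)})$ on average, and these errors are summable. Induction on the dimension by counting exceptional hyperplanes was used by Bhattacharyya, Kopparty, Schoenebeck, Sudan and Zuckerman~\cite{BKSSZ} at small distances, where the nearest polynomial is unique.

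\subsection{Low characteristic}
If $d\ge p$, the decomposition of a biased polynomial that we obtain involves a further term, built from a polynomial with values in $\Z/p^2\Z$. We therefore run the induction over the non-classical polynomials of Tao and Ziegler~\cite{TZ}, ordered first by degree and then by modulus.

\section{Concepts and tools}\label{sec:tools}

The prime $p$ is fixed throughout. Implied constants depend only on $p$ and on the degree, order or type under discussion. Logarithms are to base $2$ unless indicated otherwise. We write $\T:=\mathbb R/\Z$ and $e(\theta):=e^{2\pi i\theta}$. A \emph{space} is a finite affine space over $\F$, and subspaces and hyperplanes are always affine. A space of dimension $n\ge1$ has $p+\dots+p^n\le2p^n$ hyperplanes.

\subsection{Random subspaces}

\begin{lemma}\label{lem:var}
If $g:V\to[0,1]$ and $W$ is a uniformly random $m$-dimensional subspace of $V$, then $\E(\E_{x\in W}g(x)-\E_{x\in V}g(x))^2\le p^{-m}$.
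\end{lemma}
\begin{proof}
Take $W$ to be the image of a random injective affine map $\F^m\to V$. Two distinct points are sent to a uniformly random pair of distinct points, so the corresponding values of $g$ have non-positive covariance.
\end{proof}

\subsection{Polynomials and their types}
For a function $M$ from a space to an abelian group, let $\Delta_hM(x):=M(x+h)-M(x)$. We say that $M$ has \emph{degree at most $D$} if all its $(D+1)$-fold differences vanish. In this case
$$\partial^DM(h_1,\dots,h_D):=\Delta_{h_1}\cdots\Delta_{h_D}M(x)$$
is independent of $x$, symmetric, and additive in each variable.

\begin{definition}[Type]
A \emph{type} is a pair $\tau=(k,j)$ of integers $k\ge1$, $j\ge0$. Let $G_\tau:=\Z/p^{j+1}\Z$ and $\deg\tau:=k+j(p-1)$. A \emph{polynomial of type $\tau$} on $V$ is a function $V\to G_\tau$ of degree at most $\deg\tau$. For $\sigma=(a,i)$ we write $\sigma\prec\tau$ if $\deg\sigma<\deg\tau$, or if $\deg\sigma=\deg\tau$ and $i<j$.
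\end{definition}

This is a linear order with least element $(1,0)$, and each type has finitely many predecessors. The polynomials of type $(k,0)$ are the usual polynomials of degree at most $k$. The polynomials of any given type form a group containing the constants, and composing with an affine map preserves the type. In particular, they can be restricted to subspaces and extended from subspaces.

Choose coordinates and identify $V$ with $\{0,\dots,p-1\}^n\subseteq\Z^n$. Any integer polynomial can be \emph{reduced} modulo the polynomials $x_i(x_i-1)\cdots(x_i-p+1)$, so that all exponents are less than $p$. This does not change its values on $V$ or increase its degree. Let $\cF_k$ be the group of functions $V\to\Z$ given by finite sums $\sum_{i\ge0}p^iA_i$, where $A_i\in\Z[x_1,\dots,x_n]$ has total degree at most $k+i(p-1)$. Clearly
\begin{equation}\label{eq:filt}
\cF_a\cF_b\subseteq\cF_{a+b}\qquad\text{and}\qquad p\,\cF_{k+p-1}\subseteq\cF_k .
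\end{equation}
The following restates parts (iii) and (v) of~\cite[Lemma~1.7]{TZ}.

\begin{lemma}[Tao and Ziegler~\cite{TZ}]\label{lem:TZ}
The polynomials of type $(k,j)$ are exactly the reductions modulo $p^{j+1}$ of the members of $\cF_k$. If $M:V\to\T$ has degree at most $k+p-1$, then $pM$ has degree at most $k$.
\end{lemma}

For such an $M$ and $k\ge1$ we also have the following identity from~\cite{TZ}, in which $h_1$ appears $p$ times on the right:
\begin{equation}\label{eq:diag}
\partial^k(pM)(h_1,\dots,h_k)=-\partial^{k+p-1}M(h_1,\dots,h_1,h_2,\dots,h_k).
\end{equation}
To see this, apply $\sum_{i=1}^p\binom pi\Delta_{h_1}^i=0$ to $\Delta_{h_2}\cdots\Delta_{h_k}M$. The terms with $1<i<p$ vanish because $pM$ has degree at most $k$.

For $y\in\Z$ let $\delta(y):=(y-y^p)/p$. This induces a map $\delta:\Z/p^{j+2}\Z\to\Z/p^{j+1}\Z$. For $y\in\F$ let $\langle y\rangle$ be its representative in $\{0,\dots,p-1\}$.

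\begin{lemma}\label{lem:types}
The following hold on every space.
\begin{enumerate}[label={\rm(\roman*)}]
\item For $i\le j$, reduction modulo $p^{i+1}$ maps the polynomials of type $(k,j)$ onto those of type $(k,i)$.
\item For $j\ge1$, the polynomials of type $(k,j)$ which vanish modulo $p$ are exactly the functions $pE$ with $E$ of type $(k+p-1,j-1)$.
\item If $A$ and $B$ have types $(a,j)$ and $(b,j)$, then $AB$ has type $(a+b,j)$.
\item If $\ell$ has type $(1,0)$, then $\langle\ell\rangle\bmod p^{j+1}$ has type $(1,j)$.
\item If $R$ has type $(a,j+1)$, then $\delta(R)$ has type $(pa,j)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (iii) follow from Lemma~\ref{lem:TZ} and~\eqref{eq:filt}. Part (ii) holds because the two types have the same degree. For (iv), either $\ell$ is constant or we may take it as a coordinate.

For (v) we show that $\delta(R)\in\cF_{pa}$ for all $a\ge1$ and all $R=\sum_ip^iA_i\in\cF_a$, by induction on the number of summands. The reduced form of $A_0-A_0^p$ has degree at most $pa$ and vanishes on $V$ modulo $p$. So its coefficients are divisible by $p$, and $\delta(A_0)\in\cF_{pa}$. In general $R=A_0+pB$, where $B\in\cF_{a+p-1}\subseteq\cF_{pa}$ has fewer summands, and
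$$\delta(R)=\delta(A_0)+(1-p^{p-1})B+p^p\delta(B)-\sum_{i=1}^{p-1}\frac1p\binom piA_0^{p-i}(pB)^i.$$
We have $pB\in\cF_a$, and $\delta(B)\in\cF_{pa+p(p-1)}$ by induction. So each term lies in $\cF_{pa}$ by~\eqref{eq:filt}.
\end{proof}

\subsection{Multilinear forms}
Let $V$ be a vector space and $I$ a finite set. A \emph{form on $I$} is a multilinear map $V^I\to\F$, and $|I|$ is its \emph{order}. For $B\subseteq I$ we write $x_B:=(x_i)_{i\in B}$. The \emph{partition rank} of a form $T$ on $I$ is the least number of products $S(x_B)S'(x_{I\setminus B})$ of two forms, with $\emptyset\ne B\subsetneq I$, whose sum is $T$. Here $B$ may vary from one product to another.

\begin{theorem}[Janzer~\cite{Jan}, Mili\'cevi\'c~\cite{Mil19}]\label{thm:prank}
Let $k,t\ge2$. If a form $T$ of order $k$ satisfies $\E_x\,e(T(x)/p)\ge p^{-t}$, then $T$ has partition rank at most $t^{O(1)}$.
\end{theorem}

We also use Warning's second theorem~\cite{War}: if some polynomials over $\F$ have a common zero and their degrees sum to at most $D$, then their common zeros have density at least $p^{-D}$.

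\subsection{Objectives}
The following class of optimization problems is closed under the reductions that we will make.

\begin{definition}[Objective]
An \emph{objective} on $V$ of \emph{length} $r\ge0$ with \emph{types} $\sigma_1,\dots,\sigma_r$ is a function $\Phi:V\times G_{\sigma_1}\times\dots\times G_{\sigma_r}\to[0,1]$. A \emph{solution} on a subspace $W\subseteq V$ is a tuple $\bQ=(Q_1,\dots,Q_r)$, where $Q_i$ is a polynomial of type $\sigma_i$ on $W$. Its \emph{value} is $\E_{x\in W}\Phi(x,\bQ(x))$. We write $\opt(\Phi,W)$ for the largest value of a solution on $W$.
\end{definition}

For $f:V\to\F$, let $\Phi_f(x,y)$ be the indicator of the event $f(x)=y$, regarded as an objective with the single type $(d,0)$. Then
\begin{equation}\label{eq:RMobj}
\opt(\Phi_f,W)=1-\dist(f|_W,\RM_d).
\end{equation}

\section{Biased polynomials are given by short formulas}\label{sec:bias}

We need to express a biased polynomial through few polynomials of lower type. Moreover, the expression must still have the correct type when these polynomials are replaced by arbitrary ones of the same types. Lemma~\ref{lem:bias} below provides this. It is a quantitative variant of a theorem of Tao and Ziegler~\cite{TZ}. We follow them in using products and symmetric powers of forms, and in realizing a symmetric power by lifting to a larger modulus.

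For a type $\tau=(k,j)$ and an integer $s\ge1$, we define a formula $\Gamma_{\tau,s}$ with values in $G_\tau$. Each of its variables has a type $\sigma$ and ranges over $G_\sigma$. We set
$$\Gamma_{\tau,s}:=\begin{cases}0&\text{if }k=1,\ j=0,\\ \langle\ell\rangle+pE&\text{if }k=1,\ j\ge1,\\ \sum_{a=1}^{k-1}\sum_{i=1}^sA_{a,i}B_{a,i}+\delta(R)+pE&\text{if }k\ge2.\end{cases}$$
The variables $\ell$, $A_{a,i}$, $B_{a,i}$, $R$ and $E$ have types $(1,0)$, $(a,j)$, $(k-a,j)$, $(k/p,j+1)$ and $(k+p-1,j-1)$, respectively. The term $\delta(R)$ is present only if $p\mid k$ and $k>p$. The term $pE$ is present only if $j\ge1$.

The formula has at most $2ks$ variables. All of them have type $\prec\tau$; for $R$ this is because $k/p+p-1<k$ when $k>p$. An \emph{input} for $\Gamma_{\tau,s}$ is a tuple $\bS$ of polynomials of the prescribed types. By Lemma~\ref{lem:types},
\begin{equation}\label{eq:closed}
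\text{$\Gamma_{\tau,s}(\bS)$ has type $\tau$ for every input $\bS$ on any space.}
\end{equation}

A \emph{lower phase} (for $\tau$) is a finite sum of $\T$-valued functions $Q/p^{i+1}$, where each $Q$ is a polynomial of some type $(a,i)\prec\tau$. The lower phases on a space form a group.

\begin{lemma}\label{lem:bias}
For every type $\tau=(k,j)$ there is $C$ such that the following holds for all $t\ge2$ and all integers $s\ge t^C$. Suppose that $A$ is a polynomial of type $\tau$ and $N$ is a lower phase on $V$, and that
$$\big|\E_{x\in V}\,e(A(x)/p^{j+1}+N(x))\big|\ge p^{-t}.$$
Then $A-\Gamma_{\tau,s}(\bS)$ is constant for some input $\bS$ on $V$.
\end{lemma}

\subsection{Decomposing symmetric forms}
Let $A$ and $B$ be symmetric forms of orders $a$ and $b$. Define symmetric forms of orders $a+b$ and $aw$ by
$$(A*B)(x):=\sum_{J\subseteq[a+b],\,|J|=a}A(x_J)B(x_{[a+b]\setminus J}),\qquad A^{[w]}(x):=\sum_{\{J_1,\dots,J_w\}}A(x_{J_1})\cdots A(x_{J_w}).$$
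The second sum is over the unordered partitions of $[aw]$ into $a$-sets, and $A^{[0]}:=1$. We call $A*B$ \emph{reducible} if $a,b\ge1$.

\begin{lemma}\label{lem:sym}
Let $k,r\ge2$, and let $T$ be a symmetric form of order $k$ and partition rank at most $r$. Then $T$ is a sum of $r^{O(1)}$ reducible forms and, if $p\mid k$, one form $M^{[p]}$ with $M$ symmetric of order $k/p$.
\end{lemma}

The proof repeatedly isolates a factor by fixing the remaining variables. This is a standard device for tensor ranks; see for example~\cite{Kar}.

\begin{proof}
A \emph{$(b,w)$-product} on $I$ is a scalar times a product of forms on the blocks of a partition of $I$, where all blocks have size at most $b$ and at most $w$ blocks have size exactly $b$. Let $\rk_{b,w}$ of a form be the least number of $(b,w)$-products with that sum, or $\infty$ if there is no such representation. We will prove the following statement.
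\begin{equation}\label{eq:step}
\begin{minipage}[c]{0.85\textwidth}\em
Let $1\le b<k$ and $1\le w\le k$. If $T$ is a symmetric form on $[k]$ with $\rk_{b,w}(T)\le r$, then $\rk_{b,w-1}(T-T')\le r^{O(1)}$ for some $T'$ which is a sum of $r^{O(1)}$ forms, each of them either reducible or a multiple of some $M^{[w]}$ with $w\ge2$.
\end{minipage}
\end{equation}
We use the following observation twice. If the $b$-set $B$ is not a block of a given $(b,w)$-product, then fixing all variables outside $B$ turns it into a $(b,0)$-product on $B$.

\smallskip\noindent\textbf{Step 1:} \emph{Making the factors of order $b$ symmetric.}
Write $T$ as a sum of at most $r$ $(b,w)$-products, and consider a $b$-set $B\subseteq[k]$. Let $Z$ be the sum of those products which do not have $B$ as a block. Each of the others is a form on $B$ times a cofactor on $[k]\setminus B$. Let $U_1,\dots,U_v$ be a maximal linearly independent set of these cofactors. Then
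$$T=\sum_{i=1}^vA_i(x_B)U_i(x_{[k]\setminus B})+Z$$
for some forms $A_i$. There are points $y_1,\dots,y_v$ for which the matrix $(U_i(y_l))_{i,l}$ is invertible. So each $A_i$ is a linear combination of the forms $T(\cdot,y_l)-Z(\cdot,y_l)$. Hence $A_i$ is a symmetric form plus at most $r^2$ $(b,0)$-products.

Substituting this expresses $T$ by at most $r+r^3$ $(b,w)$-products in which every factor on $B$ is symmetric. No new factor on any other $b$-set is created. We treat all $b$-sets in turn. This yields a representation by at most $r_0=r^{O(1)}$ products in which all factors of order $b$ are symmetric.

\smallskip\noindent\textbf{Step 2:} \emph{Choosing a basis.}
Let $\cM$ be the space of symmetric forms of order $b$ spanned by these factors, so $\dim\cM\le kr_0$. Let $\rho:=2r_0(kr_0)^k$, and let $\cN$ be the span of all $M\in\cM$ with $\rk_{b,0}(M)\le\rho$. Choose a basis $M_1,M_2,\dots$ of $\cM$ and $u\ge0$ such that the $M_i$ with $i>u$ form a basis of $\cN$ and satisfy $\rk_{b,0}(M_i)\le\rho$.

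A \emph{frame} in $I\subseteq[k]$ is a pair $(\cB,c)$, where $\cB$ is a set of disjoint $b$-subsets of $I$ and $c$ assigns a basis index to each of them. Its \emph{size} is $|\cB|$, and it is \emph{free} if all these indices are at most $u$. A \emph{term} with this frame is an expression
$$\prod_{B\in\cB}M_{c(B)}(x_B)\cdot S,$$
where the \emph{coefficient} $S$ is a $(b,0)$-product on $I\setminus\bigcup\cB$. Expanding in the basis writes $T$ as a sum of at most $\rho/2$ terms with frames of size at most $w$.

\smallskip\noindent\textbf{Step 3:} \emph{Comparing coefficients.}
Suppose that at most $\rho$ terms on $I$, all with frames of size at most $w'$, sum to zero. We claim that for each free frame $(\cB,c)$ of size $w'$, the coefficients of the terms with that frame sum to zero.

This is trivial if $w'=0$. Otherwise choose $B\in\cB$ and write the sum as $\sum_iM_i(x_B)U_i(x_{I\setminus B})+Z$, where $Z$ collects the terms whose frame does not contain $B$. For each $y$, the form $\sum_iU_i(y)M_i=-Z(\cdot,y)$ has $\rk_{b,0}$ at most $\rho$, and so lies in $\cN$. Thus $U_i=0$ for all $i\le u$. In particular, $U_{c(B)}$ is a vanishing sum of at most $\rho$ terms on $I\setminus B$ with frames of size at most $w'-1$. The claim follows by induction.

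\smallskip\noindent\textbf{Step 4:} \emph{Proof of~\eqref{eq:step}.}
Let $T'$ be the sum of those terms of $T$ whose frame is free and of size $w$. Every other term has a smaller frame or contains some $M_i$ with $i>u$. So $\rk_{b,w-1}(T-T')\le\rho^2$.

As the $M_i$ are symmetric, permuting the variables maps terms to terms. Apply Step~3 to the difference between $T$ and a permuted copy of $T$. It shows that each permutation carries the total coefficient of a free frame of size $w$ to the total coefficient of the image frame. Hence this coefficient is a symmetric form $S_\alpha$ which depends only on the multiplicities $\alpha_i:=|c^{-1}(i)|$. Therefore
$$T'=\sum_\alpha M_1^{[\alpha_1]}*\dots*M_u^{[\alpha_u]}*S_\alpha ,$$
with at most $\rho$ non-zero summands. A summand is reducible unless $bw=k$ and only one $\alpha_i$ is non-zero. In that case it is a multiple of $M_i^{[w]}$, and $w\ge2$ because $b<k$. This proves~\eqref{eq:step}.

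\smallskip\noindent\textbf{Step 5:} \emph{Conclusion.}
The given form satisfies $\rk_{k-1,k}(T)\le r$. Apply~\eqref{eq:step} repeatedly, for $b=k-1,\dots,1$ and, for each $b$, for $w=k,\dots,1$. This is possible since $T-T'$ is again symmetric and $\rk_{b,0}=\rk_{b-1,k}$ for $b\ge2$. There are no $(1,0)$-products on $[k]$, so the final remainder is zero.

It remains to combine the multiples of forms $M^{[w]}$. Counting partitions gives
$$M^{[i]}*M^{[w-i]}=\binom wiM^{[w]},\qquad (M^{[l]})^{[p]}=\frac{(pl)!}{p!\,(l!)^p}M^{[pl]},\qquad (M+M')^{[p]}=\sum_{i=0}^pM^{[i]}*M'^{[p-i]}.$$
If $w$ is not a power of $p$, then $p\nmid\binom wi$ for some $0<i<w$, so $M^{[w]}$ is reducible. If $w=pl$ is a power of $p$, then the coefficient in the second identity is coprime to $p$ by Legendre's formula. Since $\lambda M^{[p]}=(\lambda M)^{[p]}$ for $\lambda\in\F$, every multiple of $M^{[w]}$ is then of the form $M'^{[p]}$. Finally, the third identity merges two such forms into one at the cost of $p-1$ reducible forms.
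\end{proof}

\subsection{From forms to polynomials}

\begin{lemma}\label{lem:classical}
Let $k,r\ge2$. Suppose that $P$ has type $(k,0)$ and that $\partial^kP$ has partition rank at most $r$. Then $P=\Gamma_{(k,0),s}(\bS)$ for some $s\le r^{O(1)}$ and some input $\bS$.
\end{lemma}
\begin{proof}
Identify the space with $\F^n$. By Lemma~\ref{lem:sym}, $\partial^kP=\sum_iA_i*B_i+M^{[p]}$ with $r^{O(1)}$ reducible summands, where the last term is absent if $p\nmid k$. If $k=p$, evaluate this at $(h,\dots,h)$. The left side is $\Delta_h^pP=0$, and each reducible form vanishes because $p\mid\binom pa$ for $0<a<p$. So $M(h)^p=0$ for all $h$. Thus the last term is only needed if $p\mid k$ and $k>p$.

Let $K$ be either $\F$ or the ring $\Z_{(p)}$ of rationals with denominator coprime to $p$. For a symmetric form $A$ of order $a$ on $K^n$, put
$$\pi(A):=\sum_\nu\frac{A(\mathbf e^\nu)}{\nu!}x^\nu\ \in\ K[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).$$
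The sum is over all $\nu\in\{0,\dots,p-1\}^n$ with $\sum_i\nu_i=a$, and the tuple $\mathbf e^\nu$ contains the $i$th unit vector $\nu_i$ times. We have $(A*B)(\mathbf e^\nu)=\sum_\mu\binom\nu\mu A(\mathbf e^\mu)B(\mathbf e^{\nu-\mu})$, and so $\pi(A*B)=\pi(A)\pi(B)$. Also, $\pi(\partial^kP)$ is the degree-$k$ part of the reduced polynomial representing $P$.

Lift $M$ to a symmetric integer form $\hat M$ such that $Y:=\pi(\hat M)$ has integer coefficients. This is possible as each $\nu!$ above is coprime to $p$. Since $p!\,\hat M^{[p]}=\hat M*\dots*\hat M$, we have $\pi(\hat M^{[p]})=Y^p/p!$. By Wilson's theorem this is congruent to $-Y^p/p$ modulo $p$.

Now regard $Y$ as a member of $\cF_{k/p}$. Reduction replaces each $x_i^p$ by terms of lower degree. So the degree-$k$ part of the reduced form of $\delta(Y)$ is $-Y^p/p$, computed in the quotient ring above. It follows that the function
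$$P':=P-\sum_i\pi(A_i)\pi(B_i)-\delta(Y)\pmod p$$
has degree at most $k-1$. We write it as one further product $P'\cdot1$, with factors of types $(k-1,0)$ and $(1,0)$, and set all unused variables to zero.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bias}]
If $\tau=(1,0)$, then $N=0$, and an affine function with non-zero bias is constant. If $k=1$ and $j\ge1$, let $\ell:=A\bmod p$. Then $A=\langle\ell\rangle+pE$ for some $E$ of the required type, by Lemma~\ref{lem:types}(i), (ii) and (iv).

So let $k\ge2$. Put $D:=\deg\tau$, $M:=A/p^{j+1}+N$ and $P:=A\bmod p$. Then $M$ has degree at most $D$. Being additive in each variable, $\partial^DM$ equals $T/p$ for some form $T$ of order $D$. By $D$ applications of the Cauchy--Schwarz inequality,
$$\E\,e(T/p)\ge|\E\,e(M)|^{2^D}\ge p^{-2^Dt}.$$
By Theorem~\ref{thm:prank}, $T$ has partition rank at most $r=t^{O(1)}$.

Consider a summand $Q/p^{i+1}$ of $N$, where $Q$ has type $(a,i)\prec\tau$. If $i<j$, it vanishes on multiplication by $p^j$. If $i\ge j$, then $a+i(p-1)<D$, so after multiplication by $p^j$ it has degree at most $a+(i-j)(p-1)<k$. Hence $p^jM-P/p$ has degree less than $k$. Applying~\eqref{eq:diag} $j$ times, we obtain
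$$\partial^kP(h_1,\dots,h_k)=(-1)^j\,T(h_1,\dots,h_1,h_2,\dots,h_k).$$

From each of the at most $r$ products representing $T$, select the factor which does not involve the last variable. Since $k\ge2$, the selected factors become polynomials in $h_1,\dots,h_{k-1}$. They have degree less than $D$ and vanish at the origin. By Warning's theorem their common zeros have density at least $p^{-rD}$. At each common zero the linear form $\partial^kP(h_1,\dots,h_{k-1},\cdot)$ is zero. Therefore $\E\,e(\partial^kP/p)\ge p^{-rD}$, and Theorem~\ref{thm:prank} shows that $\partial^kP$ has partition rank $t^{O(1)}$.

Apply Lemma~\ref{lem:classical} to $P$. By Lemma~\ref{lem:types}(i), we may lift the resulting polynomials of types $(a,0)$ and $(k/p,1)$ to polynomials of types $(a,j)$ and $(k/p,j+1)$. With these lifts, $A-\sum A_{a,i}B_{a,i}-\delta(R)$ has type $\tau$ and vanishes modulo $p$. It is zero if $j=0$, and otherwise it equals some $pE$ by Lemma~\ref{lem:types}(ii).
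\end{proof}

\section{Almost all hyperplanes preserve the optimum}\label{sec:hyper}

Let $\Phi$ be an objective on $V$. We call a hyperplane $H$ of $V$ \emph{$t$-bad} for $\Phi$ if
$$\opt(\Phi,H)>\opt(\Phi,V)+p^{-t}.$$
The following lemma is the main step of the proof. Note that the bound does not depend on the dimension of $V$.

\begin{lemma}\label{lem:hyper}
For every type $\tau$ there is $C\ge1$ such that the following holds for all integers $t\ge2$. If $\Phi$ is an objective on $V$ of length at most $t$ with all types $\prec\tau$, then at most $p^{t^C}$ hyperplanes are $t$-bad for $\Phi$.
\end{lemma}

We first construct one list of polynomials which serves all hyperplanes at once. The decomposition used is a weak regularity lemma in the style of Frieze and Kannan~\cite{FK}. Bhowmick and Lovett~\cite{BL} used such decompositions in the list decoding of Reed--Muller codes.

\begin{lemma}\label{lem:list}
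Let $\tau=(k,j)$ be a type and $t\ge2$. There is an integer $s\le t^{O(1)}$ such that for every space $V$ and every $f:V\to\mathbb C$ with $|f|\le1$ there is a set $\cL$ of at most $p^{O(t)}$ polynomials of type $\tau$ on $V$ with the following property. Suppose that $H$ is a hyperplane, $A$ is a polynomial of type $\tau$ on $H$, $N$ is a lower phase on $H$, and
$$\big|\E_{x\in H}f(x)\,e(A(x)/p^{j+1}+N(x))\big|>p^{-t}.$$
Then $A=P|_H+\Gamma_{\tau,s}(\bS)$ for some $P\in\cL$ and some input $\bS$ on $H$.
\end{lemma}
\begin{proof}
A \emph{phase} is a function $P/p^{j+1}+N'$, where $P$ has type $\tau$ and $N'$ is a lower phase. The phases form a group which contains $\ell/p$ for every affine function $\ell$. Every phase on a hyperplane extends to a phase on $V$.

Let $\eta:=p^{-t-2}$ and start with $g:=f$. As long as there is a phase $M$ on $V$ for which $c:=\E_V\,g\,e(M)$ satisfies $|c|>\eta$, replace $g$ by $g-c\,e(-M)$. Each step decreases $\E_V|g|^2$ by $|c|^2$. So we arrive at a decomposition
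$$f=\sum_ic_i\,e(-M_i)+g$$
with at most $\eta^{-2}$ phases $M_i=P_i/p^{j+1}+N_i$, where $|c_i|\le1$ and $|\E_V\,g\,e(M)|\le\eta$ for all phases $M$. Let $\cL$ consist of all sums of some $P_i$ and a constant.

Now let $H=\{\ell=0\}$, $A$ and $N$ be as in the statement. Extend $A/p^{j+1}+N$ to a phase $M$ on $V$. Then
$$|\E_H\,g\,e(M)|=\Big|\sum_{a\in\F}\E_V\,g\,e(M+a\ell/p)\Big|\le p\eta.$$
As $p^{-t}-p\eta\ge\eta$, there is an $i$ with $|\E_H\,e(M-M_i)|\ge\eta^3$. The result follows by applying Lemma~\ref{lem:bias} on $H$ to $A-P_i|_H$ and $N-N_i|_H$, with $3t+6$ in place of $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hyper}]
We use induction on the type. If $\tau=(1,0)$, then $\Phi$ has length $0$ and $\opt(\Phi,H)$ is just the average of $\Phi$ over $H$. Let $n:=\dim V$. By Lemma~\ref{lem:var} and Chebyshev's inequality, at most $2p^n\cdot p^{2t}p^{-(n-1)}=2p^{2t+1}$ hyperplanes are $t$-bad.

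Now assume the lemma for $\tau=(k,j)$. To prove it for the next type, consider an objective $\Phi$ of length at most $t$ with all types $\preceq\tau$. Write it as $\Phi(x,y,z)$, where $y\in G_\tau^a$ collects the arguments of type $\tau$ and $z\in G'$ collects the others. With $D:=\deg\tau$ we have $|G_\tau^a\times G'|\le p^{Dt}$. Fourier expansion in $(y,z)$ gives
\begin{equation}\label{eq:fourier}
\Phi(x,y,z)=\sum_{\lambda\in G_\tau^a}\ \sum_{\chi\in\widehat{G'}}f_{\lambda,\chi}(x)\,e(\lambda\cdot y/p^{j+1})\,\chi(z),\qquad |f_{\lambda,\chi}|\le1 .
\end{equation}
Apply Lemma~\ref{lem:list} to each $f_{\lambda,\chi}$, with $t':=(D+1)t+1$ in place of $t$. Let $\Gamma:=\Gamma_{\tau,s}$ be the resulting formula and let $\cL$ be the union of the resulting lists. Then $s\le t^{O(1)}$ and $|\cL|\le p^{O(t)}$.

\smallskip\noindent\textbf{Step 1:} \emph{The reduced objectives.}
A \emph{template} $\theta$ consists of an invertible $a\times a$ matrix $\Lambda$ over $G_\tau$, an integer $0\le u\le a$, and polynomials $P_1,\dots,P_u\in\cL$. There are $p^{O(t^2)}$ templates.

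For each template we define an objective $\Phi_\theta$ on $V$. Besides $x$, its arguments are
\begin{itemize}
\item the arguments $z$ of $\Phi$,
\item for each $i\le u$, a copy $w_i$ of the variables of $\Gamma$, and
\item for each $u<i\le a$, a variable $v_i$ of type $(k,j-1)$.
\end{itemize}
The value of $\Phi_\theta$ is the average of $\Phi(x,\Lambda^{-1}y',z)$ over all $y'\in G_\tau^a$ such that
$$y'_i=P_i(x)+\Gamma(w_i)\ \text{ for }i\le u,\qquad y'_i\equiv v_i\pmod{p^j}\ \text{ for }i>u.$$
If $j=0$, the variables $v_i$ and the congruences are omitted. All types of $\Phi_\theta$ are $\prec\tau$. Its length is at most $t''$, for some integer $t''$ with $t<t''\le t^{O(1)}$ which does not depend on $\theta$.

Below, $\xi$ denotes a uniformly random element of $\{0\}^u\times\{0,\dots,p-1\}^{a-u}$.

\smallskip\noindent\textbf{Step 2:} \emph{Every template satisfies $\opt(\Phi_\theta,V)\le\opt(\Phi,V)$.}
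Take a solution for $\Phi_\theta$ on $V$, and let $\bR$, $\bS_i$ and $Q_i$ be the polynomials which it assigns to $z$, $w_i$ and $v_i$. For $i\le u$ let $A'_i:=P_i+\Gamma(\bS_i)$, which has type $\tau$ by~\eqref{eq:closed}. For $i>u$ let $A_i'$ be a lift of $Q_i$ of type $\tau$, which exists by Lemma~\ref{lem:types}(i); if $j=0$, take $A_i':=0$. Then for every $\xi$, the pair $(\Lambda^{-1}(\bA'+p^j\xi),\bR)$ is a solution for $\Phi$ on $V$. Its expected value equals the value of the given solution for $\Phi_\theta$.

\smallskip\noindent\textbf{Step 3:} \emph{For every hyperplane $H$, some template satisfies $\opt(\Phi_\theta,H)\ge\opt(\Phi,H)-p^{-t-1}$.}
Let $(\bA,\bR)$ be an optimal solution for $\Phi$ on $H$. By~\eqref{eq:fourier} its value is $\sum_{\lambda,\chi}I_{\lambda,\chi}$, where
$$I_{\lambda,\chi}:=\E_{x\in H}\,f_{\lambda,\chi}(x)\,e(\lambda\cdot\bA(x)/p^{j+1})\,\chi(\bR(x)).$$
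Call $\lambda$ \emph{heavy} if $|I_{\lambda,\chi}|>p^{-t'}$ for some $\chi$. Let $X\subseteq\F^a$ be the linear span of the reductions modulo $p$ of the heavy vectors. Choose heavy vectors $\lambda_1,\dots,\lambda_u$ whose reductions form a basis of $X$. Add vectors $\lambda_{u+1},\dots,\lambda_a$ so that the reductions form a basis of $\F^a$. The matrix $\Lambda$ with rows $\lambda_1,\dots,\lambda_a$ is then invertible over $G_\tau$.

Each $\lambda_i\cdot\bA$ has type $\tau$, and each $\chi(\bR)$ equals $e(N)$ for a lower phase $N$. So for $i\le u$, Lemma~\ref{lem:list} gives $P_i\in\cL$ and an input $\bS_i$ on $H$ with $\lambda_i\cdot\bA=P_i|_H+\Gamma(\bS_i)$. This defines a template $\theta$.

Consider the solution for $\Phi_\theta$ on $H$ which assigns $\bR$ to $z$, $\bS_i$ to $w_i$, and $\lambda_i\cdot\bA\bmod p^j$ to $v_i$. Its value is
$$\E_\xi\,\E_{x\in H}\,\Phi\big(x,\bA(x)+p^j\Lambda^{-1}\xi,\bR(x)\big)=\sum_{\lambda,\chi}I_{\lambda,\chi}\ \E_\xi\,e(\lambda\cdot\Lambda^{-1}\xi/p).$$
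The last expectation is $1$ if $\lambda\bmod p$ lies in $X$, and $0$ otherwise. So only terms in which $\lambda$ is not heavy are lost, and the value changes by at most $p^{Dt}p^{-t'}=p^{-t-1}$. This completes Step~3.

\smallskip
Now let $H$ be $t$-bad for $\Phi$, and take $\theta$ from Step~3. By Step~2,
$$\opt(\Phi_\theta,H)>\opt(\Phi,V)+p^{-t}-p^{-t-1}\ge\opt(\Phi_\theta,V)+p^{-t''}.$$
Thus $H$ is $t''$-bad for $\Phi_\theta$. The family of objectives $\Phi_\theta$ does not depend on $H$. By the induction hypothesis, the number of $t$-bad hyperplanes is therefore at most $p^{O(t^2)}p^{(t'')^{O(1)}}\le p^{t^{O(1)}}$.
\end{proof}

\section{The optimum is estimable}\label{sec:upper}

We now iterate Lemma~\ref{lem:hyper} along a random chain of subspaces.

\begin{theorem}\label{thm:sample}
For every type $\tau$ there is $C$ such that the following holds for all $r\ge1$ and $0<\eps\le1/2$. Let $\Phi$ be an objective on $V$ of length at most $r$ with all types $\preceq\tau$. Suppose $\dim V\ge m\ge(r+\log(1/\eps))^C$, and let $W$ be a uniformly random $m$-dimensional subspace of $V$. Then
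$$\E\,|\opt(\Phi,W)-\opt(\Phi,V)|\le\eps.$$
\end{theorem}
\begin{proof}
Let $n:=\dim V$ and $W_n:=V$. For $i=n,\dots,m+1$, let $W_{i-1}$ be a uniformly random hyperplane of $W_i$. By symmetry $W_m$ is uniformly distributed, so we may take $W=W_m$.

Let $C_0$ be the constant of Lemma~\ref{lem:hyper} for the successor of $\tau$, and put $t_i:=\lfloor(i/2)^{1/C_0}\rfloor$. If $C$ is large, then $t_i\ge r+1$ for all $i\ge m$. Condition on $W_i$ and apply Lemma~\ref{lem:hyper} to the restriction of $\Phi$ to $W_i$. Of the at least $p^i$ hyperplanes of $W_i$, at most $p^{i/2}$ are $t_i$-bad. Hence
$$\E\,\opt(\Phi,W_{i-1})-\E\,\opt(\Phi,W_i)\le p^{-t_i}+p^{-i/2}\le2p^{-t_i}.$$
Let $Y:=\opt(\Phi,W)-\opt(\Phi,V)$. Each integer $t$ equals $t_i$ for at most $2(t+1)^{C_0}$ values of $i$. Summing over $i$ therefore gives
$$\E Y\le4\sum_{t\ge t_m}(t+1)^{C_0}p^{-t}=O(2^{-t_m/2}).$$
In the other direction, restrict a fixed optimal solution on $V$ to $W$. Lemma~\ref{lem:var} then gives $\E\max\{-Y,0\}\le p^{-m/2}$. So
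$$\E|Y|=\E Y+2\,\E\max\{-Y,0\}\le O(2^{-t_m/2})+2p^{-m/2},$$
which is at most $\eps$ if $C$ is large.
\end{proof}

By~\eqref{eq:RMobj}, Theorem~\ref{thm:RMsample} is the case $\Phi=\Phi_f$.

Reading all of $W$ would take quasipolynomially many queries. We can do better because $W$ carries few solutions. In the next statement, a \emph{query} at $x$ reveals all the functions $\Phi_i(x,\cdot)$.

\begin{theorem}\label{thm:estimate}
For every type $\tau$ there is $C$ such that the following holds for all $r,K\ge1$ and $0<\eps\le1/2$. Let $\Phi_1,\dots,\Phi_K$ be objectives on $\F^n$ of length at most $r$, whose types are known and $\preceq\tau$. Then $\max_i\opt(\Phi_i,\F^n)$ can be estimated within $\eps$, with probability at least $2/3$, using at most $\eps^{-2}(r+\log(K/\eps))^C$ non-adaptive queries.
\end{theorem}
\begin{proof}
Let $C_1$ be the constant of Theorem~\ref{thm:sample}. Choose a uniformly random subspace $W$ of dimension $m:=\min\{n,\lceil(r+\log(12K/\eps))^{C_1}\rceil\}$. Choose $q$ independent uniformly random points of $W$ and query them. For each $i$ and each solution $\bQ$ for $\Phi_i$ on $W$, compute the average of $\Phi_i(x,\bQ(x))$ over these points. Return the largest of these averages.

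By Theorem~\ref{thm:sample} and Markov's inequality, with probability at least $5/6$ we have $|\opt(\Phi_i,W)-\opt(\Phi_i,\F^n)|\le\eps/2$ for all $i$. (This is trivial if $m=n$.) Let $D:=\deg\tau$. By Lemma~\ref{lem:TZ}, each $\Phi_i$ has at most $p^{O(r(m+1)^D)}$ solutions on $W$. By Hoeffding's inequality and a union bound, some
$$q=O\big(\eps^{-2}(\log K+r(m+1)^D)\big)$$
ensures that, with probability at least $5/6$, every computed average is within $\eps/2$ of the value of its solution.
\end{proof}

Taking $K=r=1$ and $\Phi_1=\Phi_f$ proves the upper bound in Theorem~\ref{thm:main}.

\section{Logarithmic factors are necessary}\label{sec:lower}

For $y\in\F$ let $\psi(y):=\sum_{a\in\F\setminus\{0\}}e(ay/p)$. Thus $\psi(0)=p-1$, and $\psi(y)=-1$ otherwise. We need to know that a random polynomial is very unlikely to be biased on a given large set. For $p=2$, such bounds were proved by Ben-Eliezer, Hod and Lovett~\cite{BHL} for the whole space, and by Alrabiah, Goodman, Mosheiff and Ribeiro~\cite{AGMR} for arbitrary sets. We give a version of their moment argument for all $p$, using a count of rank-one tensors similar to that in~\cite{BHHKK}.

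\begin{lemma}\label{lem:tail}
For every $d\ge1$ there is $c_0>0$ such that the following holds for all sufficiently large $q$. If $X\subseteq\F^n$ has size $q$ and $R$ is a uniformly random polynomial of type $(d,0)$, then
$$\Pro\big[\E_{x\in X}\psi(R(x))>q^{-c_0}\big]\le2^{-c_0\log^dq}.$$
\end{lemma}
\begin{proof}
Let $b:=\lfloor(\log_pq)/(3d)\rfloor$. We first show the following for every $k\ge0$.
\begin{equation}\label{eq:span}
\begin{minipage}[c]{0.85\textwidth}\em
If $S\subseteq(\F^b)^k$ has density greater than $kp^{-b/2}$, then the tensors $u_1\otimes\dots\otimes u_k$ with $(u_1,\dots,u_k)\in S$ span a space of dimension at least $(b/2)^k$.
\end{minipage}
\end{equation}
This is trivial for $k=0$. For $k\ge1$, more than $p^{b/2}$ vectors $u_1$ have a fibre of density greater than $(k-1)p^{-b/2}$. Among them are at least $b/2$ linearly independent ones, and we apply induction to their fibres.

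A uniformly random affine map $\phi:\F^n\to(\F^b)^d$ has pairwise independent values. Since $p^{2db}<q$, Chebyshev's inequality and a union bound give a $\phi$ for which every fibre contains at most $2qp^{-db}$ points of $X$. Fix this $\phi$.

Let $\beta:=\E_{x\in X}\psi(R(x))$ and $t:=2\lceil(b/2)^{d-1}\rceil$. For independent uniform $x_1,\dots,x_t\in X$,
$$\E\beta^t=\sum_{a\in(\F\setminus\{0\})^t}\Pro\Big[\sum_ia_iQ(x_i)=0\text{ for all $Q$ of type }(d,0)\Big].$$
Write $\phi(x_i)=(u_{i,1},\dots,u_{i,d})$ and $w_i:=u_{i,1}\otimes\dots\otimes u_{i,d-1}$. The event above implies $\sum_ia_iw_i\otimes u_{i,d}=0$. At the cost of a factor $2^t$, we may bound the probability of this as if all $u_{i,l}$ were independent and uniform.

If the $w_i$ span at least $t/2$ dimensions, the equation holds with conditional probability at most $p^{-bt/2}$. Otherwise, at least $t/2$ of the $w_i$ lie in the span of their predecessors, and this span has dimension less than $(b/2)^{d-1}$. By~\eqref{eq:span}, this happens with probability at most $2^t(dp^{-b/2})^{t/2}$. Altogether, $\E\beta^t\le(8pd\,p^{-b/4})^t$. As $t$ is even, Markov's inequality gives $\Pro[\beta>p^{-b/8}]\le(8pd\,p^{-b/8})^t$. The lemma follows since $b=\Omega(\log q)$ and $bt=\Omega(\log^dq)$.
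\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $\kappa>0$ be small in terms of $p$ and $d$. Let $\eps$ be sufficiently small, and let $n$ be sufficiently large in terms of $\eps$. Put $\gamma:=8\eps$ and $q:=\lfloor\kappa\gamma^{-2}\log^d(1/\gamma)\rfloor$. Suppose that some $(n,\eps)$-estimator makes at most $q$ queries.

In the \emph{null} distribution, $f$ is uniformly random. In the \emph{planted} distribution, we first choose $P$ of type $(d,0)$ uniformly at random. Then, independently for each $x$, we set $f(x):=P(x)$ with probability $\gamma$, and otherwise choose $f(x)$ uniformly. There are at most $p^{(n+1)^d}$ polynomials of type $(d,0)$. So by Hoeffding's inequality, with probability at least $0.99$ the distance $\dist(f,\RM_d)$ is at least $1-1/p-\eps/2$ in the null case and at most $1-1/p-3\eps$ in the planted case.

Hence some deterministic algorithm distinguishes the two distributions with advantage at least $1/4$. We may assume that it makes exactly $q$ distinct queries $x_1,\dots,x_q$, with answers $y_1,\dots,y_q$. Let $\E_0$ denote expectation under the null distribution, in which the $y_i$ are independent and uniform. For polynomials $P$ and $R$ put
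$$L_P:=\prod_{i=1}^q\big(1+\gamma\psi(y_i-P(x_i))\big),\qquad Z_R:=\prod_{i=1}^q\big(1+\gamma^2\psi(R(x_i))\big).$$
The likelihood ratio of the answer sequence is $L:=\E_PL_P$. We obtain a contradiction by showing that $\E_0|L-1|<1/4$.

For uniform $y\in\F$ we have $\E\psi(y-a)=0$ and $\E\psi(y-a)\psi(y-a')=\psi(a-a')$. Each $x_i$ is determined by the earlier answers. So averaging over $y_q,\dots,y_1$ in turn gives
\begin{equation}\label{eq:mart}
\E_0\big[L_PL_{P'}/Z_{P-P'}\big]=1\qquad\text{for all }P,P'.
\end{equation}
In particular $\E_0L_P^2\le\exp(p\gamma^2q)$. Let $B:=1000\exp(p\gamma^2q)$ and $\tilde L:=\E_P[L_P\mathbf 1_{\{L_P\le B\}}]$. Then $\tilde L\le L$ and $\E_0(L-\tilde L)\le\E_P\E_0L_P^2/B\le10^{-3}$.

Now let $P,P'$ be independent and uniform. Splitting according to whether $Z_{P-P'}\le1.001$ and using~\eqref{eq:mart}, we get
$$\E_0\tilde L^2\le1.001+B^2\,\Pro[Z_{P-P'}>1.001].$$
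In this probability the answers follow the null distribution, so the query set $X$ is independent of the uniformly random polynomial $R:=P-P'$. We have $Z_R\le\exp(\gamma^2q\,\E_{x\in X}\psi(R(x)))$, and $\gamma^2q^{1-c_0}\to0$ as $\eps\to0$. So by Lemma~\ref{lem:tail} the probability is at most $2^{-c_0\log^dq}$.

On the other hand, $q\ge1/\gamma$ and $B^2\le10^6\exp(2p\kappa\log^d(1/\gamma))$. By the choice of $\kappa$ and $\eps$, it follows that $\E_0\tilde L^2\le1.002$. Since $\E_0\tilde L\ge0.999$, we have $\E_0(\tilde L-1)^2\le0.004$. Thus $\E_0|L-1|\le10^{-3}+\sqrt{0.004}<1/4$, as required.
\end{proof}

\section{Applications}\label{sec:app}

We give two further consequences of Theorem~\ref{thm:estimate}.

\subsection{Estimating the distance to degree-structural properties}
A \emph{pattern} of length $r$ and degree at most $d$ consists of integers $1\le d_1,\dots,d_r\le d$ and a function $\Psi:\F^r\to\F$. A function \emph{fits} the pattern if it equals $\Psi(Q_1,\dots,Q_r)$ for some $\F$-valued polynomials $Q_i$ of degree at most $d_i$. A property is \emph{degree-structural} if it consists of the functions which fit at least one of finitely many given patterns. Examples include being a product of two quadratics, being the square of a cubic, and being a function of boundedly many polynomials of bounded degree.

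Bhattacharyya, Fischer, Hatami, Hatami and Lovett~\cite{BFHHL} proved that all these properties are testable, and so $q_\bP(\eps)$ is finite by~\cite{HL}. We obtain a bound which is nearly quadratic in $1/\eps$ and polynomial in the length of the patterns.

\begin{corollary}\label{cor:struct}
For every $d\ge1$ there is $C$ such that the following holds. If $\bP$ is defined by $K$ patterns of length at most $r$ and degree at most $d$, then $q_\bP(\eps)\le\eps^{-2}(r+\log(K/\eps))^C$ for all $0<\eps\le1/2$.
\end{corollary}
\begin{proof}
For each pattern, consider the objective with types $(d_i,0)$ whose value at $(x,y)$ is the indicator of $f(x)=\Psi(y)$. The largest optimum of these objectives is $1-\dist(f,\bP)$. Apply Theorem~\ref{thm:estimate}.
\end{proof}

For instance, let $d\ge2$ and consider the sums of $s$ products $A_iB_i$, where $\deg A_i\le a_i$ and $\deg B_i\le d-a_i$ for some $0<a_i<d$. These are described by at most $d^s$ patterns of length $2s$. So the distance to this class can be estimated with $\eps^{-2}(s+\log(1/\eps))^{O(1)}$ queries.

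\subsection{Estimating the correlation with non-classical polynomials}
For $f:\F^n\to\mathbb C$, let $\|f\|_{u^{d+1}}$ be the maximum of $|\E_xf(x)e(M(x))|$ over all $M:\F^n\to\T$ of degree at most $d$. This is the quantity which the inverse theorem~\cite{TZ} compares with the Gowers $U^{d+1}$-norm.

\begin{corollary}
For every $d\ge1$ there is $C$ such that the following holds for all $0<\eps\le1/2$. If $|f|\le1$, then $\|f\|_{u^{d+1}}$ can be estimated within $\eps$, with probability at least $2/3$, from at most $\eps^{-2}\log^C(2/\eps)$ values of $f$.
\end{corollary}
\begin{proof}
Write $d=k+j(p-1)$ with $1\le k\le p-1$. By~\cite[Lemma~1.7(vi)]{TZ}, every $M$ of degree at most $d$ takes its values in a coset of $p^{-j-1}\Z/\Z$. So up to a constant, the functions $M$ are exactly the $A/p^{j+1}$ with $A$ of type $(k,j)$. Let $K:=\lceil10/\eps\rceil$. For $1\le i\le K$ define an objective with the single type $(k,j)$ by
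$$\Phi_i(x,y):=\tfrac12\big(1+\mathrm{Re}\,[f(x)\,e(i/K+y/p^{j+1})]\big).$$
Then $2\max_i\opt(\Phi_i,\F^n)-1$ is within $\pi/K\le\eps/2$ of $\|f\|_{u^{d+1}}$. Apply Theorem~\ref{thm:estimate} with $\eps/4$ in place of $\eps$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFNS} N.~Alon, E.~Fischer, I.~Newman, and A.~Shapira, \emph{A combinatorial characterization of the testable graph properties: it's all about regularity}, SIAM J. Comput. \textbf{39} (2009), 143--167.

\bibitem{AKKLR} N.~Alon, T.~Kaufman, M.~Krivelevich, S.~Litsyn, and D.~Ron, \emph{Testing Reed--Muller codes}, IEEE Trans. Inform. Theory \textbf{51} (2005), 4032--4039.

\bibitem{AGMR} O.~Alrabiah, J.~Goodman, J.~Mosheiff, and J.~Ribeiro, \emph{Low-degree polynomials are good extractors}, preprint (2024).

\bibitem{BHL} I.~Ben-Eliezer, R.~Hod, and S.~Lovett, \emph{Random low-degree polynomials are hard to approximate}, Comput. Complexity \textbf{21} (2012), 63--81.

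\bibitem{BFHHL} A.~Bhattacharyya, E.~Fischer, H.~Hatami, P.~Hatami, and S.~Lovett, \emph{Every locally characterized affine-invariant property is testable}, Proceedings of STOC 2013.

\bibitem{BKSSZ} A.~Bhattacharyya, S.~Kopparty, G.~Schoenebeck, M.~Sudan, and D.~Zuckerman, \emph{Optimal testing of Reed--Muller codes}, Proceedings of FOCS 2010; arXiv:0910.0641.

\bibitem{BL} A.~Bhowmick and S.~Lovett, \emph{The list decoding radius of Reed--Muller codes over small fields}, Proceedings of STOC 2015.

\bibitem{BHHKK} A.~Bhrushundi, P.~Harsha, P.~Hatami, S.~Kopparty, and M.~Kumar, \emph{On multilinear forms: bias, correlation, and tensor rank}, Proceedings of APPROX/RANDOM 2020.

\bibitem{BLR} M.~Blum, M.~Luby, and R.~Rubinfeld, \emph{Self-testing/correcting with applications to numerical problems}, J. Comput. System Sci. \textbf{47} (1993), 549--595.

\bibitem{BC} J.~Bri\"et and D.~Castro-Silva, \emph{A near-optimal quadratic Goldreich--Levin algorithm}, arXiv:2505.13134 (2025).

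\bibitem{CS} G.~Carenini and C.~Seth, \emph{Testing implies distance estimation with polynomial loss}, arXiv:2611.04276 (2026).

\bibitem{FN} E.~Fischer and I.~Newman, \emph{Testing versus estimation of graph properties}, SIAM J. Comput. \textbf{37} (2007), 482--501.

\bibitem{FK} A.~Frieze and R.~Kannan, \emph{Quick approximation to matrices and applications}, Combinatorica \textbf{19} (1999), 175--220.

\bibitem{GL} O.~Goldreich and L.~A. Levin, \emph{A hard-core predicate for all one-way functions}, Proceedings of STOC 1989, 25--32.

\bibitem{GT} B.~Green and T.~Tao, \emph{The distribution of polynomials over finite fields, with applications to the Gowers norms}, Contrib. Discrete Math. \textbf{4} (2009), 1--36.

\bibitem{HL} H.~Hatami and S.~Lovett, \emph{Estimating the distance from testable affine-invariant properties}, Proceedings of FOCS 2013.

\bibitem{Jan} O.~Janzer, \emph{Polynomial bound for the partition rank vs the analytic rank of tensors}, Discrete Anal. (2020), Paper No.~7.

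\bibitem{JKKO} F.~Joos, J.~Kim, D.~K\"uhn, and D.~Osthus, \emph{A characterization of testable hypergraph properties}, arXiv:1707.03303 (2017).

\bibitem{Kar} T.~Karam, \emph{High-rank subtensors of high-rank tensors}, preprint (2022).

\bibitem{KR} T.~Kaufman and D.~Ron, \emph{Testing polynomials over general fields}, SIAM J. Comput. \textbf{36} (2006), 779--802.

\bibitem{KLT} D.~Kim, A.~Li, and J.~Tidor, \emph{Cubic Goldreich--Levin}, arXiv:2207.13281 (2022).

\bibitem{LMS} S.~Lovett, R.~Meshulam, and A.~Samorodnitsky, \emph{Inverse conjecture for the Gowers norm is false}, Theory Comput. \textbf{7} (2011), 131--145.

\bibitem{Mil19} L.~Mili\'cevi\'c, \emph{Polynomial bound for partition rank in terms of analytic rank}, Geom. Funct. Anal. \textbf{29} (2019), 1503--1530.

\bibitem{Mil26} L.~Mili\'cevi\'c, \emph{A quasipolynomial inverse theorem for the $\mathsf U^k(\F_p^n)$ norm in the high characteristic}, arXiv:2609.33733 (2026).

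\bibitem{Sam} A.~Samorodnitsky, \emph{Low-degree tests at large distances}, Proceedings of STOC 2007; arXiv:math/0604353.

\bibitem{TZ} T.~Tao and T.~Ziegler, \emph{The inverse conjecture for the Gowers norm over finite fields in low characteristic}, Ann. Comb. \textbf{16} (2012), 121--188. Numbering as in arXiv:1101.1469.

\bibitem{War} E.~Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn Chevalley}, Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

\end{thebibliography}

\end{document}
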